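\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prob}{Problem}
\newtheorem{theoalpha}{Theorem}
\renewcommand{\thetheoalpha}{\Alph{theoalpha}}

\newcommand{\bR}{\mathbb R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sd}{\mathsf d}
\newcommand{\cH}{\mathsf c_{\mathsf H}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\Haus}{\mathcal H}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{Flats and the growth of distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every metric space $\sH$, either all finite subsets of Hilbert space embed almost isometrically into $\sH$, or there is $\beta>0$ such that, for every $N$, some $N$-point subset of Hilbert space requires distortion $\Omega(N^\beta)$. Consequently, the largest distortion needed to embed an $N$-point metric space into $\sH$ is either $O(\log N)$ or at least a power of $N$. This answers a question of Mendel on intermediate growth rates, and the Hilbertian case of his question on quantitative dichotomies for $L_p$. Both results follow from a dichotomy in each dimension $k$: either some $k$-dimensional normed space is finitely representable in $\sH$, or the $k$-dimensional grids incur polynomial distortion. In the latter case, the compact subsets of $\sH$ of topological dimension at least $k$ have Hausdorff dimension bounded away from $k$.
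\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A recurring theme in the local theory of Banach spaces is that a space which contains uniformly isomorphic copies of certain model spaces also contains almost isometric copies. One of the aims of the Ribe program is to find what remains of such rigidity when the linear structure is removed. The resulting statements are known as metric dichotomies. Their systematic study was proposed in \cite{ALNRRV}, where they serve to delimit the use of embeddings in approximation algorithms, and \cite{Men09} is a survey of the subject.

Given metric spaces $\sX$ and $\sH$, we write $\cH(\sX)$ for the infimum of the numbers $D\ge1$ for which there are $s>0$ and $f\colon\sX\to\sH$ with
\[
s\,\sd_\sX(x,y)\le \sd_\sH(f(x),f(y))\le sD\,\sd_\sX(x,y)\qquad(x,y\in\sX).
\]
We say that $\sX$ is \emph{finitely representable} in $\sH$ if $\cH(A)=1$ for every finite $A\subset\sX$. The supremum of $\cH(A)$ over the subsets $A\subset \sX$ with at most $N$ points is denoted by $D_N(\sH,\sX)$, and the supremum over all metric spaces with at most $N$ points by $D_N(\sH)$. The basic qualitative dichotomy is due to Matou\v{s}ek.

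\begin{theo}\label{thm:Mat}\cite{Mat92}
Let $p\in[1,\infty]$ and let $\sH$ be a metric space. Either $L_p$ is finitely representable in $\sH$, or $D_N(\sH,L_p)\to\infty$.
\end{theo}

Theorem \ref{thm:Mat} comes with no rate of divergence. For subsets of the line the rate is polynomial: either $\bR$ is finitely representable in $\sH$, or $D_N(\sH,\bR)=\Omega(N^\beta)$ for some $\beta>0$ (see \cite{Mat92,MN13}). For $L_1$, a power of $\log N$ follows from the work of Bourgain, Milman, and Wolfson \cite{BMW86}. The class of all finite metric spaces was treated by Mendel and Naor by means of metric cotype.

\begin{theo}\label{thm:MN}\cite{MN08}
For every metric space $\sH$, either $D_N(\sH)=1$ for all $N$, or $D_N(\sH)=\Omega((\log N)^\gamma)$ for some $\gamma>0$.
\end{theo}

Mendel asked whether there is a substantial quantitative dichotomy for the finite subsets of $L_p$, ``and in particular for $L_2$'' \cite[Question 4]{Men09}. Our first result shows that Hilbert space behaves like the line.

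\begin{theoalpha}\label{thm:A}
Let $\sH$ be a metric space. Either $\ell_2$ is finitely representable in $\sH$, or there are $c,\beta>0$ such that $D_N(\sH,\ell_2)\ge cN^\beta$ for all $N$.
\end{theoalpha}

No other $L_p$ satisfies a polynomial dichotomy. Indeed, for $p\neq2$ the space $L_p$ is not finitely representable in $\ell_2$, while $D_N(\ell_2)=O(\log N)$ by Bourgain's embedding theorem \cite{Bou85}.

A second question from \cite{Men09} concerns the possible orders of growth of $D_N(\sH)$. Bourgain's bound is sharp \cite{LLR95}, so $\log N$ occurs. For even $d$, the sequence $D_N(\ell_2^d)$ is of order $N^{2/d}$ up to logarithmic factors \cite{Mat90}, so arbitrarily small powers occur as well. Mendel asked whether $D_N(\sH)$ can be both $\omega(\log N)$ and $N^{o(1)}$ \cite[Question 3]{Men09}. It cannot.

\begin{theoalpha}\label{thm:B}
There is a universal constant $C$ such that every metric space $\sH$ satisfies exactly one of the following assertions.
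\begin{enumerate}[(i)]
\item $D_N(\sH)=1$ for all $N$.
\item There are $c,\gamma>0$ such that $c(\log N)^\gamma\le D_N(\sH)\le C\log N$ for all $N\ge2$.
\item There are $c,\beta>0$ such that $D_N(\sH)\ge cN^\beta$ for all $N$.
\end{enumerate}
\end{theoalpha}

The new part of Theorem \ref{thm:B} is the gap between (ii) and (iii). Both theorems come from a dichotomy that holds in each fixed dimension.

\begin{defi}
Let $k\ge1$ be an integer. A metric space $\sH$ \emph{has $k$-flats} if some $k$-dimensional normed space is finitely representable in $\sH$.
\end{defi}

If $\sH$ has $k$-flats, then the grids $\{0,\dots,m\}^k\subset\ell_\infty^k$ embed into $\sH$ with bounded distortion. If it does not, their distortion is polynomial.

\begin{theoalpha}\label{thm:C}
If $\sH$ has no $k$-flats, then there are $c,\beta>0$ such that
\[
\cH\big(\{0,\dots,m\}^k\big)\ge cm^\beta\qquad\text{for all }m\ge1.
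\]
\end{theoalpha}

For $k=1$ this is the dichotomy for the line, which is proved by iterating a strict triangle inequality across scales. For $k\geq 2$, an embedding whose distortion is a small power of $m$ may stretch different directions by very different amounts, and the places where different families of parallel lines are mapped nearly geodesically need not coincide. Quantitative metric differentiation \cite{AS14} does not remove this difficulty, since it measures errors relative to the Lipschitz constant and may return a degenerate seminorm.

We therefore replace length by $k$-dimensional Hausdorff content, and we deform the image of the grid inside an ambient $\ell_\infty$-space. In the absence of $k$-flats, a definite fraction of the content can be removed each time the resolution is coarsened by a fixed factor (Proposition \ref{prop:decay}). Where the content is very dense, we merge balls. Where it is very sparse, we cut and fill. In the remaining places the image resembles an Ahlfors regular, purely unrectifiable set, and we collapse it with a theorem of Bate \cite{Bat20}.

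The same argument bounds Hausdorff dimension from below, with no doubling or connectivity assumption.

\begin{theoalpha}\label{thm:D}
If $\sH$ has no $k$-flats, then there is $\alpha>0$ such that every compact subset of $\sH$ of topological dimension at least $k$ has Hausdorff dimension at least $k+\alpha$.
\end{theoalpha}

The principle that uniform non-flatness raises dimension goes back to Bishop and Jones \cite{BJ97} for planar continua. It was extended by G.~David \cite{Dav04} to higher-dimensional subsets of Euclidean spaces, and by Azzam \cite{Azz15} to connected metric spaces. G.~C.~David and Le Donne \cite{DLD20} combined Bate's theorem with stable values of maps to $\bR^k$ in order to find rectifiable subsets, and we borrow that combination. The idea of turning the absence of normed spaces in limits into a gain in a filling problem is due to Wenger \cite{Wen11}.

Section \ref{sec:surgery} contains the tools that do not depend on $\sH$. The decay of content is established in Section \ref{sec:decay}, and the four theorems are deduced in Section \ref{sec:proofs}.

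\section{Surgeries and a filling inequality}\label{sec:surgery}

From now on $\sH$ is a subset of $E=\ell_\infty(\sH)$, via the Kuratowski embedding. Balls are closed and have positive radius unless we say otherwise, and $Y$ always denotes a compact metric space. We will use three standard facts freely.
\begin{itemize}
\item A Lipschitz map from a subset of a metric space into $E$, or into $\ell_\infty^l$, extends to the whole space with the same constant.
\item Every ball of $E$ is a $1$-Lipschitz retract of $E$.
\item A continuous map from a closed subset of a metric space into a convex subset of $E$ extends continuously, with values in that convex set \cite{Dug51}.
\end{itemize}

A \emph{cover} of a set in $E$ is a finite family $\cB=\{B(x_i,r_i)\}_i$ of balls whose union contains the set. Its \emph{$j$-cost} is $|\cB|_j=\sum_i r_i^j$. The points $x_i$ are its \emph{centers}, and when $j$ and $\cB$ are understood we write
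\[
\mu=\sum_i r_i^j\,\delta_{x_i}.
\]

\begin{defi}
Fix an integer $j\ge1$, a continuous map $\varphi\colon Y\to E$, and a cover $\cB$ of $\varphi(Y)$. A \emph{surgery} in a ball $B$ consists of a continuous map $\psi\colon Y\to E$, a subfamily $\cB'\subset\cB$ of balls contained in $B$, and a finite family $\cN$ of balls, such that
\begin{enumerate}[(i)]
\item $\psi=\varphi$ outside $\varphi^{-1}(B)$, and $\psi(\varphi^{-1}(B))\subset B$;
\item $(\cB\setminus\cB')\cup\cN$ is a cover of $\psi(Y)$.
\end{enumerate}
Its \emph{gain} is $|\cB'|_j-|\cN|_j$. The ball $B(x,t)$ is \emph{$\eta$-good} if it admits a surgery with gain at least $\eta\,\mu(B(x,3t))$.
\end{defi}

The first lemma says that surgeries in disjoint balls do not interfere.

\begin{lemm}\label{lem:cover}
Let $A$ be a set of centers of $\cB$, and suppose that each $x\in A$ is the center of an $\eta$-good ball. Then there are pairwise disjoint balls $B_1,\dots,B_q$ among these, and a continuous map $\psi\colon Y\to E$, such that
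\begin{enumerate}[(i)]
\item $\psi=\varphi$ outside $\bigcup_i\varphi^{-1}(B_i)$, and $\psi(\varphi^{-1}(B_i))\subset B_i$ for each $i$;
\item $\psi(Y)$ has a cover of $j$-cost at most $|\cB|_j-\eta\mu(A)$, in which each ball either belongs to $\cB$ or has radius at most that of some $B_i$.
\end{enumerate}
\end{lemm}

\begin{proof}
Vitali's covering lemma gives disjoint good balls $B_i=B(x_i,t_i)$ such that $A\subset\bigcup_iB(x_i,3t_i)$. Let $(\psi_i,\cB_i',\cN_i)$ be the corresponding surgeries, and put $\psi=\varphi+\sum_i(\psi_i-\varphi)$. Then (i) holds.

We claim that $\psi(Y)$ is covered by $\cB\setminus\bigcup_i\cB_i'$ together with $\bigcup_i\cN_i$. If $\varphi(y)\notin\bigcup_iB_i$, then a ball of $\cB$ containing $\psi(y)=\varphi(y)$ is contained in no $B_i$, so it has been kept. If $\varphi(y)\in B_i$, then $\psi(y)\in B_i$ lies in a ball of $\cN_i$ or in a ball of $\cB\setminus\cB_i'$. In the second case that ball meets $B_i$, so it is contained in no other $B_{i'}$ and has been kept too.

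The family $\cN_i$ is only needed to cover points of $B_i$, so any of its balls whose radius exceeds $t_i$ can be replaced by $B_i$. Finally, the families $\cB_i'$ are disjoint, so the gains add up to at least $\eta\sum_i\mu(B(x_i,3t_i))\ge\eta\mu(A)$.
\end{proof}

The next two lemmas are proved together. Lemma \ref{lem:fill} is a form of the isoperimetric inequality for Hausdorff content of Liokumovich, Lishak, Nabutovsky, and Rotman \cite{LLNR22}, and the induction follows the scheme of Gromov \cite{Gro83} and Wenger \cite{Wen05}. We give the argument because it is the intermediate statement, Lemma \ref{lem:thin}, that we need later.

\begin{lemm}\label{lem:thin}
For every integer $j\ge1$ there is $\vep_j\in(0,10^{-j}]$ with the following property, where $\eta_j=1/(2\cdot9^j)$. Let $\cB$ be a cover of $\varphi(Y)$ with radii at most $s/2$, and let $x$ be a center such that
\[
\mu(B(x,s))<\vep_j(s/100)^j.
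\]
Then there is $t\in(0,s/100)$ such that $\mu(B(x,t))=\vep_jt^j$ and $B(x,3t)$ is $\eta_j$-good.
\end{lemm}

\begin{lemm}\label{lem:fill}
For every integer $j\ge1$ there is $C_j>0$ with the following property. Let $Z\subset Y$ be closed, let $B\subset E$ be a ball, and let $a>0$. If $\varphi\colon Z\to B$ is continuous and $\varphi(Z)$ has a cover of $j$-cost at most $a^j$, then $\varphi$ has a continuous extension $\psi\colon Y\to B$ whose image has a cover of $(j+1)$-cost at most $C_ja^{j+1}$.
\end{lemm}

\begin{proof}[Proof of Lemma \ref{lem:thin} for $j$, assuming Lemma \ref{lem:fill} for $j-1$ if $j\ge2$]
Write $\vep=\vep_j$, and let $t$ be the largest $u\in(0,s]$ such that $\mu(B(x,u))\ge\vep u^j$. It exists because $x$ is an atom of $\mu$ and $u\mapsto\mu(B(x,u))$ is non-decreasing. The hypothesis gives $t<s/100$, and maximality gives
\begin{equation}\label{eq:stop}
\mu(B(x,t))=\vep t^j,\qquad \mu(B(x,u))\le\vep u^j\quad(t\le u\le s).
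\end{equation}
Suppose that $B(z,r)\in\cB$ meets $B(x,3t)$, and let $u=\norm{z-x}$. Since $u\le3t+r<s$, \eqref{eq:stop} gives $r\le\max\{u,t\}/10$, and hence $u\le4t$. These balls therefore have total $j$-cost at most $\vep(4t)^j$.

A ball of radius $r$ meets the sphere $\{v:\norm{v-x}=\rho\}$ only for $\rho$ in an interval of length $2r$. By averaging, there is $\rho\in[2t,3t]$ such that the balls of $\cB$ meeting this sphere satisfy
\[
\sum r^{j-1}\le 2\cdot4^j\vep\,t^{j-1}.
\]
Let $Y'=\varphi^{-1}(B(x,\rho))$, and let $Z$ be the preimage of the sphere.

If $j=1$, the last sum is an integer smaller than $1$. Thus $Z$ is empty, and we set $\psi=x$ on $Y'$. If $j\ge2$, Lemma \ref{lem:fill} extends $\varphi|_Z$ to a map $\psi\colon Y'\to B(x,\rho)$ whose image has a cover of $j$-cost at most $C_{j-1}(2\cdot4^j\vep)^{j/(j-1)}t^j$. In both cases, provided that $\vep_j$ is small enough, $\psi(Y')$ has a cover $\cN$ with $|\cN|_j\le\vep t^j/2$.

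Set $\psi=\varphi$ outside $Y'$. This gives a continuous map, since $\psi=\varphi$ on $Z$. Let $\cB'$ consist of the balls of $\cB$ centered in $B(x,t)$. They are contained in $B(x,\rho)$, so they are not needed to cover $\varphi(Y\setminus Y')$. Hence $(\psi,\cB',\cN)$ is a surgery in $B(x,3t)$. By \eqref{eq:stop}, its gain is at least $\vep t^j/2\ge\eta_j\mu(B(x,9t))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fill} for $j$, assuming Lemma \ref{lem:thin} for $j$]
We may assume that $Z$ is not empty. We construct maps $\varphi_n\colon Z\to E$, starting from $\varphi_0=\varphi$, and covers $\cB_n$ of $\varphi_n(Z)$ with
\[
M_n:=|\cB_n|_j\le(1-\eta_j)^na^j.
\]
Given $\varphi_n$ and $\cB_n$, every center satisfies the hypothesis of Lemma \ref{lem:thin} when $s$ is large. Lemma \ref{lem:cover} then produces $\varphi_{n+1}$ and $\cB_{n+1}$ by surgeries in disjoint balls $B(x_i,3t_i)$ with $\sum_i\vep_jt_i^j\le M_n$.

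The linear homotopy from $\varphi_n$ to $\varphi_{n+1}$ is covered by $\cB_n$ and the balls $B(x_i,3t_i)$. Concatenating, we get a homotopy from $\varphi$ to $\varphi_n$ whose image has a cover of $j$-cost at most
\[
b^j:=\eta_j^{-1}(1+3^j/\vep_j)\,a^j,
\]
and thus of $(j+1)$-cost at most $b^{j+1}$. Moreover, $\norm{\varphi_{n+1}-\varphi_n}_\infty\le6(M_n/\vep_j)^{1/j}$ is summable, so $L:=\sup_n\norm{\varphi_n}_\infty$ is finite.

Next we contract $\varphi_n$ linearly to $0$. If a ball of $\cB_n$ of radius $r$ meets $\varphi_n(Z)$, then its track lies within distance $2r$ of a segment of length at most $L$. This track is covered by at most $L/r+1$ balls of radius $3r$. Since $r\le a$, the contraction has a cover of $(j+1)$-cost at most $3^{j+1}(L+a)M_n$, which is less than $b^{j+1}$ for large $n$.

We have obtained a homotopy $h\colon Z\times[0,1]\to E$ from $\varphi$ to $0$ whose image has a cover of $(j+1)$-cost at most $2b^{j+1}$. Let $U$ be the union of the concentric open balls with doubled radii. Extend $h$ by $0$ on $Y\times\{1\}$, and then continuously to $Y\times[0,1]$. By compactness, there is an open set $V\supset Z$ such that $h(V\times[0,1])\subset U$. Take a continuous $\lambda\colon Y\to[0,1]$ that equals $0$ on $Z$ and $1$ outside $V$. The map $y\mapsto h(y,\lambda(y))$ extends $\varphi$ and takes values in $U$. Composing it with a $1$-Lipschitz retraction onto $B$ proves the lemma, with $C_j=2^{j+2}(b/a)^{j+1}$.
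\end{proof}

\section{Absence of flats implies decay of content}\label{sec:decay}

Throughout this section $\sH$ has no $k$-flats, and costs, gains, and the measure $\mu$ refer to $j=k$ unless otherwise indicated. We denote the $k$-dimensional Hausdorff measure by $\Haus^k$. A subset $S$ of a metric space is \emph{purely $k$-unrectifiable} if it meets every Lipschitz image of a subset of $\bR^k$ in an $\Haus^k$-null set.

We need two results from geometric measure theory. The first follows from Kirchheim's metric differentiation theorem and area formula.

\begin{theo}\label{thm:Kir}\cite{Kir94}
Let $g$ be a Lipschitz map from a Borel set $A\subset\bR^k$ to a metric space, with $\Haus^k(g(A))>0$. For every $\lambda>1$ there are a norm $\norm{\cdot}$ on $\bR^k$ and a Borel set $A'\subset A$ of positive Lebesgue measure such that
\[
\lambda^{-1}\norm{u-v}\le\sd(g(u),g(v))\le\lambda\norm{u-v}\qquad(u,v\in A').
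\]
\end{theo}

\begin{theo}\label{thm:Bate}\cite[Theorem 1.1]{Bat20}
Let $G$ be a complete metric space, and let $S\subset G$ be a purely $k$-unrectifiable Borel set such that $\Haus^k(S)<\infty$ and
\[
\liminf_{s\to0}s^{-k}\,\Haus^k(S\cap B(z,s))>0\qquad\text{for $\Haus^k$-almost every }z\in S.
\]
Then, for every $l\geq1$, the maps $p$ with $\Haus^k(p(S))=0$ are dense, for the uniform norm, among the bounded $1$-Lipschitz maps from $G$ to Euclidean $\bR^l$.
\end{theo}

The following consequence of Theorem \ref{thm:Kir} is the only place where the assumption on $\sH$ is used directly.

\begin{lemm}\label{lem:unrect}
Every compact metric space $G$ that is finitely representable in $\sH$ is purely $k$-unrectifiable.
\end{lemm}

\begin{proof}
Otherwise, some Lipschitz map from a subset of $\bR^k$ to $G$ has an image of positive measure. Since $G$ is complete, we may take its domain to be closed. By Lebesgue's density theorem, a set of positive measure in $\bR^k$ contains a homothetic copy of every finite set. Theorem \ref{thm:Kir} thus provides, for each $\lambda>1$, a $k$-dimensional normed space all of whose finite subsets $A$ satisfy $\cH(A)\le\lambda^2$. A cluster point of these spaces in the Banach--Mazur compactum, as $\lambda\to1$, is finitely representable in $\sH$. This is a contradiction.
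\end{proof}

We fix two constants that depend only on $k$:
\[
\kappa=\vep_k/100^k,\qquad\Lambda=2\cdot4^k.
\]
Given a cover $\cB$ and numbers $\delta,t>0$, we call a center $z$ \emph{regular} if
\begin{equation}\label{eq:regular}
\kappa s^k\le\mu(B(z,s))\le\Lambda s^k\qquad\text{for all }s\in[2\delta t,10t],
\end{equation}
and \emph{irregular} otherwise.

\begin{lemm}\label{lem:regular}
There is $\delta\in(0,1/10)$, depending only on $\sH$ and $k$, with the following property. Let $t>0$, let $\varphi\colon Y\to E$ be continuous, and let $\cB$ be a cover of $\varphi(Y)$ whose radii are at most $\delta t$ and whose centers are within distance $\delta t$ of $\sH$. Suppose that $x$ is a regular center, and that the irregular centers in $B(x,3t)$ have $\mu$-measure at most $\delta t^k$. Then $B(x,3t)$ admits a surgery with gain at least $\kappa t^k/2$. In particular, it is $\eta$-good for $\eta=\kappa/(2\cdot9^k\Lambda)$.
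\end{lemm}

\begin{proof}
Suppose that there are counterexamples $(\varphi_n,\cB_n)$, with measures $\mu_n$, for a sequence $\delta_n\to0$. After applying a homothety of $E$, we may assume that $x=0$ and $t=1$. This replaces $\sH$ by a rescaled copy and does not change $\cH$. We will construct the required surgery for large $n$.

\smallskip\noindent\emph{Step 1: the limit space.}
Let $G_n$ be the finite set of regular centers in $B(0,3)$. By \eqref{eq:regular}, for $2\delta_n\le s\le1$, a subset of $G_n$ whose mutual distances exceed $2s$ has at most $4^k\Lambda/(\kappa s^k)$ points. By Gromov's compactness theorem, after passing to a subsequence we may regard the spaces $G_n$ as subsets of one compact metric space $W$, converging in Hausdorff distance to a compact set $G$. We may also assume that the points $0\in G_n$ converge to $o\in G$, and that the measures $\mu_n|_{G_n}$ converge weakly to a measure $\nu$ on $G$.

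The packing bound passes to $G$, so $\Haus^k(G)<\infty$. The upper bound in \eqref{eq:regular} gives $\nu(B(z,s))\le\Lambda s^k$ for $z\in G$ and $s\le1$. Hence $\nu$ is dominated by a constant multiple of $\Haus^k$. The irregular centers in $B(0,3)$ have mass at most $\delta_n$, so the lower bound gives
\[
\nu(B(z,s))\ge\kappa(s/2)^k\qquad\text{whenever }z\in G\text{ and }\sd(z,o)+s<3.
\]
It follows that $S=\{z\in G:\sd(z,o)<3\}$ has positive lower density at each of its points.

The points of $G_n$ are within $\delta_n$ of a rescaled copy of $\sH$, so $G$ is finitely representable in $\sH$. By Lemma \ref{lem:unrect}, the set $S\subset G$ satisfies all the hypotheses of Theorem \ref{thm:Bate}.

\smallskip\noindent\emph{Step 2: collapsing the limit.}
The choices in this step do not depend on $n$. Take $\tau\in(0,1/40)$ such that
\begin{equation}\label{eq:tau}
2^k\cdot10\tau\cdot3^k\Lambda\le\kappa/10.
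\end{equation}
Let $z_1,\dots,z_l$ be $\tau/3$-dense in $G$, and define $p\colon W\to\ell_\infty^l$ by $p(w)=(\sd(w,z_i))_{i\le l}$. Then take $\tau'\in(0,1/40)$ such that
\begin{equation}\label{eq:tau'}
(\sqrt l+1)^k\cdot10\tau'\cdot3^k\Lambda\le\kappa/10.
\end{equation}
Applying Theorem \ref{thm:Bate} to $p/\sqrt l$, we find a $\sqrt l$-Lipschitz map $p'\colon G\to\ell_\infty^l$ such that $\norm{p'-p}\le\tau'/2$ on $G$ and $\Haus^k(p'(S))=0$. The set $S_0=\{z\in G:\sd(z,o)\le2\}$ is compact. Therefore $p'(S_0)$ is contained in a finite union $U$ of open balls of $\ell_\infty^l$ whose total $k$-cost is at most $\kappa/10$.

\smallskip\noindent\emph{Step 3: returning to $E$.}
Choose $z_i^n\in G_n$ converging to $z_i$, and define $p_n\colon E\to\ell_\infty^l$ by $p_n(v)=(\norm{v-z_i^n})_{i\le l}$. This map is $1$-Lipschitz, and it is isometric on $\{z_1^n,\dots,z_l^n\}$. Hence there is a $1$-Lipschitz map $g_n\colon\ell_\infty^l\to B(0,3)$ such that $g_n(p_n(z_i^n))=z_i^n$ for all $i$.

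Extend $p'$ to $W$, restrict it to $G_n$, and extend it again to $E$, keeping the Lipschitz constant $\sqrt l$ each time. Call the result $p_n'$. For large $n$ we have
\begin{equation}\label{eq:close}
\norm{g_n(p_n(z))-z}\le\tau,\qquad\norm{p_n'(z)-p_n(z)}\le\tau'\qquad(z\in G_n).
\end{equation}
Since $U$ is a neighborhood of the compact set $p'(S_0)$, we also have, for large $n$,
\begin{equation}\label{eq:U}
p_n'(B(z,\delta_n))\subset U\qquad(z\in G_n,\ \norm z\le2).
\end{equation}

An interval of length $1/2$ contains at least $1/(10\tau)$ disjoint closed intervals of length $3\tau$. Since $\mu_n(B(0,3))\le3^k\Lambda$, there is an interval $[\rho-\tau,\rho+2\tau]\subset[9/4,11/4]$ such that the centers whose norm lies in it have mass at most $10\tau\cdot3^k\Lambda$. In the same way, there is $[\rho'-\tau',\rho'+2\tau']\subset[3/2,2]$ for which the corresponding mass is at most $10\tau'\cdot3^k\Lambda$. We call $\{\rho\le\norm v\le\rho+\tau\}$ the \emph{outer layer} and $\{\rho'\le\norm v\le\rho'+\tau'\}$ the \emph{inner layer}.

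Let $\chi\colon E\to[0,1]$ be the $1/\tau$-Lipschitz radial function that equals $1$ for $\norm v\le\rho$ and $0$ for $\norm v\ge\rho+\tau$. Define $\chi'$ likewise from $\rho'$ and $\tau'$. Put
\begin{align*}
u_n(v)&=(1-\chi'(v))\,p_n(v)+\chi'(v)\,p_n'(v),\\
\Phi_n(v)&=(1-\chi(v))\,v+\chi(v)\,g_n(u_n(v)).
\end{align*}
The map $\Phi_n$ is the identity outside $B(0,11/4)$, and it sends $B(0,3)$ into itself. By \eqref{eq:close} at $z=0$, the difference $p_n'-p_n$ is bounded on $B(0,3)$ uniformly in $n$. Thus $\Phi_n$ is $L$-Lipschitz on $B(0,3)$ for some $L$ that does not depend on $n$.

\smallskip\noindent\emph{Step 4: the gain.}
Let $\psi=\Phi_n\circ\varphi_n$, and let $\cB'$ consist of the balls of $\cB_n$ that are contained in $B(0,3)$. For large $n$, the map $\Phi_n$ is the identity on all the other balls of $\cB_n$. We form $\cN$ by covering $\Phi_n(B(z,r))$ for each $B(z,r)\in\cB'$. There are five cases.
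\begin{enumerate}[(a)]
\item \emph{The center $z$ is irregular.} We use $B(\Phi_n(z),Lr)$. The total cost is at most $L^k\delta_n$.

\item \emph{The center is regular and the ball lies in $\{\norm v<\rho'\}$.} There $\Phi_n=g_n\circ p_n'$. By \eqref{eq:U}, the images of all these balls lie in $g_n(U)$, which has a cover of cost at most $\kappa/10$.

\item \emph{The center is regular and the ball meets the inner layer.} Then $\chi=1$ on the ball. For $v\in B(z,r)$, \eqref{eq:close} gives
\[
\norm{u_n(v)-u_n(z)}\le\sqrt l\,r+\frac r{\tau'}\norm{p_n'(z)-p_n(z)}\le(\sqrt l+1)r.
\]
We use $B(\Phi_n(z),(\sqrt l+1)r)$. By \eqref{eq:tau'} and the choice of $\rho'$, the total cost is at most $\kappa/10$.

\item \emph{The center is regular and the ball meets the outer layer.} Then $\chi'=0$ on the ball. For $v\in B(z,r)$, \eqref{eq:close} gives
\[
\norm{\Phi_n(v)-\Phi_n(z)}\le r+\frac r\tau\norm{g_n(p_n(z))-z}\le2r.
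\]
We use $B(\Phi_n(z),2r)$. By \eqref{eq:tau} and the choice of $\rho$, the total cost is at most $\kappa/10$.

\item \emph{The center is regular and the ball lies between the layers or beyond the outer layer.} On this ball $\Phi_n$ equals $g_n\circ p_n$ or the identity. We use $B(\Phi_n(z),r)$, and the cost does not change.
\end{enumerate}
The balls in case (b) include all those with a regular center in $B(0,1)$, so their original cost is at least $\kappa-\delta_n$. The gain of $(\psi,\cB',\cN)$ is therefore at least
\[
\kappa-\delta_n-\frac{3\kappa}{10}-L^k\delta_n.
\]
This exceeds $\kappa/2$ for large $n$, which is the desired contradiction. The last assertion of the lemma follows from $\mu(B(x,9t))\le\Lambda(9t)^k$.
\end{proof}

We can now combine the three ways of lowering the cost.

\begin{prop}\label{prop:decay}
There are $K\ge1$ and $\theta\in(0,1)$ with the following property. Let $R>0$, and let $\varphi\colon Y\to E$ be a continuous map whose values are within distance $R$ of $\sH$. Suppose that $\varphi(Y)$ has a cover with radii at most $R$ and $k$-cost $M$. Then there is a continuous map $\psi\colon Y\to E$, with $\norm{\psi-\varphi}_\infty\le KR$, whose image has a cover with radii at most $KR$ and $k$-cost at most $\theta M$.
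\end{prop}

\begin{proof}
We may assume that every ball of the cover meets $\varphi(Y)$, so that all centers are within distance $2R$ of $\sH$. Take $\delta$ and $\eta$ from Lemma \ref{lem:regular}, put $t=2R/\delta$, and define $\sigma>0$ by
\[
2\sigma(1+6^k\Lambda/\delta)=1/2.
\]
Let $A_+$ and $A_-$ be the sets of centers at which the upper and the lower bound in \eqref{eq:regular}, respectively, fail for some $s\in[2\delta t,10t]$.

Assume first that $\mu(A_+)\ge\sigma M$. Vitali's lemma gives disjoint balls $B(x_i,s_i)$, with $s_i\in[2\delta t,10t]$ and $\mu(B(x_i,s_i))>\Lambda s_i^k$, such that $A':=\bigcup_iB(x_i,3s_i)$ contains $A_+$. The balls of the cover that are centered in $A'$ lie in $\bigcup_iB(x_i,4s_i)$, and
\[
\sum_i(4s_i)^k\le\frac{4^k}{\Lambda}\mu(A')=\frac12\mu(A').
\]
We take $\psi=\varphi$ and replace those balls by the balls $B(x_i,4s_i)$. The cost drops by at least $\sigma M/2$.

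Assume next that $\mu(A_-)\ge\sigma M$. By Lemma \ref{lem:thin} and the choice of $\kappa$, each point of $A_-$ is the center of an $\eta_k$-good ball of radius at most $t$. Lemma \ref{lem:cover} lowers the cost by at least $\eta_k\sigma M$.

In the remaining case, the set $I$ of irregular centers satisfies $\mu(I)\le2\sigma M$. Let $J$ be the set of regular centers $x$ such that $\mu(I\cap B(x,3t))>\delta t^k$. A ball of radius $3t$ that contains a regular center has mass at most $\Lambda(6t)^k$. Hence
\[
\delta t^k\mu(J)\le\sum_{z\in I}\mu(\{z\})\,\mu(J\cap B(z,3t))\le2\sigma M\Lambda(6t)^k.
\]
By the choice of $\sigma$, the centers outside $I\cup J$ have mass at least $M/2$. By Lemma \ref{lem:regular}, each of them is the center of an $\eta$-good ball of radius $3t$. Lemma \ref{lem:cover} lowers the cost by at least $\eta M/2$.

In all cases the new radii are at most $40t$, and $\norm{\psi-\varphi}_\infty\le6t$. We can thus take $K=80/\delta$ and $\theta=1-\min\{\sigma/2,\eta_k\sigma,\eta/2\}$.
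\end{proof}

Iterating Proposition \ref{prop:decay} across scales gives the main result of this section. Its point is that the hypothesis involves an exponent strictly larger than $k$.

\begin{theo}\label{thm:content}
If $\sH$ has no $k$-flats, then there are $\alpha>0$ and $C\ge1$ with the following property. Let $\varphi\colon Y\to E$ be continuous, and suppose that $\varphi(Y)$ has a cover $\{B(x_i,r_i)\}_i$ with centers in $\sH$. Put
\[
a=\Big(\sum_ir_i^{k+\alpha}\Big)^{1/(k+\alpha)}.
\]
Then there is a continuous map $\psi\colon Y\to E$, with $\norm{\psi-\varphi}_\infty\le Ca$, whose image has a cover of $k$-cost at most $(Ca)^k$.
\end{theo}

\begin{proof}
Define $\alpha$ by $\theta(3K)^\alpha=1$. Fix $0<R_0<\min_ir_i$, and let
\[
R_n=(3K)^nR_0,\qquad Y_n=\bigcup_{r_i\le R_n}\varphi^{-1}(B(x_i,r_i)).
\]
We construct continuous maps $\psi_n\colon Y\to E$ with $\norm{\psi_n-\varphi}_\infty\le R_n$, together with covers of $\psi_n(Y_n)$ whose radii are at most $2R_n$ and whose $k$-costs $M_n$ satisfy
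\begin{equation}\label{eq:induction}
R_n^\alpha M_n\le2^k(3K)^{k+\alpha}\sum_{r_i\le R_n}r_i^{k+\alpha}.
\end{equation}
Since $Y_0$ is empty, we start with $\psi_0=\varphi$ and $M_0=0$.

The set $\psi_n(Y_n)$ is within distance $2R_n$ of $\sH$. Apply Proposition \ref{prop:decay} to $\psi_n|_{Y_n}$ with $R=2R_n$, or do nothing if $Y_n$ is empty. This perturbs $\psi_n$ on $Y_n$ by at most $2KR_n$. Extend the perturbation continuously to $Y$ with the same bound, and let $\psi_{n+1}$ be the perturbed map. Then $\norm{\psi_{n+1}-\varphi}_\infty\le R_{n+1}$, and $\psi_{n+1}(Y_n)$ has a cover with radii at most $2R_{n+1}$ and cost at most $\theta M_n$.

To cover the rest of $\psi_{n+1}(Y_{n+1})$, add the balls $B(x_i,2R_{n+1})$ for which $R_n<r_i\le R_{n+1}$. For these indices $R_{n+1}\le3Kr_i$. Since $\theta R_{n+1}^\alpha=R_n^\alpha$, we obtain
\[
R_{n+1}^\alpha M_{n+1}\le R_n^\alpha M_n+2^k(3K)^{k+\alpha}\sum_{R_n<r_i\le R_{n+1}}r_i^{k+\alpha},
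\]
which gives \eqref{eq:induction} for $n+1$.

Stop at the first $n$ with $R_n\ge a$. Then $Y_n=Y$ and $R_n\le3Ka$, and \eqref{eq:induction} yields $M_n\le2^k(3K)^{k+\alpha}a^k$. The map $\psi=\psi_n$ is as required.
\end{proof}

\section{Distortion of grids and Hausdorff dimension}\label{sec:proofs}

A small perturbation of the identity of a cube still covers most of the cube. Comparing this fact with Theorem \ref{thm:content} gives the lower bound for grids.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $Q=\{0,\dots,m\}^k$, and suppose that $f\colon Q\to\sH$ satisfies
\[
s\norm{u-v}_\infty\le\norm{f(u)-f(v)}\le sD\norm{u-v}_\infty\qquad(u,v\in Q).
\]
Extend $f$ to an $sD$-Lipschitz map $\varphi$ from $Y=[0,m]^k$ to $E$, and extend $f^{-1}$ to a $1/s$-Lipschitz map $\pi\colon E\to\ell_\infty^k$. Every point of $Y$ is within distance $1/2$ of $Q$. Hence the balls $B(f(u),sD)$, $u\in Q$, cover $\varphi(Y)$, and $\norm{\pi(\varphi(y))-y}_\infty\le D$ for all $y\in Y$.

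Let $\psi$ be given by Theorem \ref{thm:content}, where now $a=sD(m+1)^{k/(k+\alpha)}$. Put $b=(C+1)a/s$. Then
\[
\norm{\pi(\psi(y))-y}_\infty\le b\qquad(y\in Y).
\]
We claim that $m\le4b$. We may assume that $b<m/2$. For $w\in[b,m-b]^k$, the map $y\mapsto w+y-\pi(\psi(y))$ sends $Y$ into itself. By Brouwer's theorem it has a fixed point, so $w\in\pi(\psi(Y))$. On the other hand, $\pi(\psi(Y))$ is covered by cubes of total volume at most $(2Ca/s)^k\le(2b)^k$. Thus $m-2b\le2b$, which proves the claim. It follows that
\[
D\ge\frac{m}{4(C+1)(m+1)^{k/(k+\alpha)}}\ge\frac{m^{\alpha/(k+\alpha)}}{8(C+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Dvoretzky's theorem \cite{Dvo61}, for every $d$ and $\vep>0$, each normed space of sufficiently large dimension contains a $(1+\vep)$-isomorphic copy of $\ell_2^d$. So if $\sH$ has $k$-flats for every $k$, then $\ell_2$ is finitely representable in $\sH$.

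Otherwise, fix $k$ such that $\sH$ has no $k$-flats. For $N\ge2^k$, let $m=\lfloor N^{1/k}\rfloor-1$, so that $m\ge N^{1/k}/3$. The grid $\{0,\dots,m\}^k$ has at most $N$ points, and its Euclidean metric is within a factor $\sqrt k$ of its $\ell_\infty$-metric. With $c$ and $\beta$ from Theorem \ref{thm:C}, we get
\[
D_N(\sH,\ell_2)\ge\frac{c}{3^\beta\sqrt k}\,N^{\beta/k}.
\]
The values $N<2^k$ are absorbed in the constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The three assertions exclude one another. If $\ell_2$ is not finitely representable in $\sH$, then (iii) follows from Theorem \ref{thm:A}. If it is, then $D_N(\sH)\le D_N(\ell_2)\le C\log N$ by Bourgain's embedding theorem, and Theorem \ref{thm:MN} shows that (i) or (ii) holds.
\end{proof}

For general compact sets, Brouwer's theorem is replaced by a classical fact from dimension theory \cite[Theorem VI.2]{HW41}. If a compact metric space $Y$ has topological dimension at least $k$, then some continuous map $g\colon Y\to\bR^k$ has a \emph{stable value}, that is, a value attained by every continuous map that is sufficiently close to $g$.

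\begin{proof}[Proof of Theorem \ref{thm:D}]
Take $\alpha$ and $C$ from Theorem \ref{thm:content}, and let $Y\subset\sH$ be compact with topological dimension at least $k$. Choose $g\colon Y\to\ell_\infty^k$, a point $w$, and $\vep>0$ such that every continuous map within $3\vep$ of $g$ attains $w$. By translation, the image of every continuous map within $2\vep$ of $g$ contains $B(w,\vep)$. Choose also an $L$-Lipschitz map $g_1\colon E\to\ell_\infty^k$ that is within $\vep$ of $g$ on $Y$.

Suppose that the Hausdorff dimension of $Y$ is less than $k+\alpha$. Then $Y$ has covers with centers in $Y$ and arbitrarily small $(k+\alpha)$-cost $a^{k+\alpha}$. Take one with $LCa<\vep$, and apply Theorem \ref{thm:content} to the inclusion $Y\to E$. The resulting map $g_1\circ\psi$ is within $2\vep$ of $g$, so its image has volume at least $(2\vep)^k$. But this image is covered by cubes of total volume at most $(2LCa)^k$, a contradiction.
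\end{proof}

\section{Concluding remarks and open problems}

The exponents in Theorems \ref{thm:A} and \ref{thm:B} must depend on $\sH$, as the spaces $\ell_2^d$ show. Our proof gives no estimate for them, because the constant $\delta$ in Lemma \ref{lem:regular} is obtained by compactness. For a given $k$, all the other constants are explicit functions of $k$ and $\delta$.

\begin{prob}
Suppose that $\cH(A)\ge1+\vep$ for some $n$-point set $A\subset\ell_2$. Find an explicit lower bound, in terms of $n$ and $\vep$, for the exponent $\beta$ in Theorem \ref{thm:A}.
\end{prob}

Every $L_p$ contains $\ell_2$ isometrically, so Theorem \ref{thm:A} also shows that $D_N(\sH,L_p)$ is either $O(\log N)$ or at least a power of $N$. It gives no lower bound when $\ell_2$ is finitely representable in $\sH$ and $L_p$ is not. Thus we have not answered the following part of \cite[Question 4]{Men09}.

\begin{prob}
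Let $p\in(1,\infty)\setminus\{2\}$. If $L_p$ is not finitely representable in $\sH$, must $D_N(\sH,L_p)$ grow at least like a power of $\log N$?
\end{prob}

Finally, Theorem \ref{thm:B} does not determine which rates occur in case (ii). In particular, our method says nothing about the following question.

\begin{prob}\cite[Question 2]{Men09}
Are there a metric space $\sH$ and $\gamma\in(0,1)$ such that $D_N(\sH)$ is unbounded and $D_N(\sH)=O((\log N)^\gamma)$?
\end{prob}

\end{document}
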